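# Global regularity of optimal transport between almost convex domains

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove global regularity of quadratic optimal transport between non-convex domains under a single one-sided volume condition, which allows edges and corners. For continuous densities the potential lies in $W^{2,p}$ for every $p<\infty$. For $C^{1,\beta}$ boundaries and $C^\beta$ densities it lies in $C^{2,\beta}$. The permitted amount of non-convexity depends neither on $p$ nor on the smoothness of the boundaries. For Dini densities the optimal map has modulus of continuity $r\exp(C\sqrt{\log(1/r)})$. In dimension at least three the square root cannot be replaced by a smaller power, even for convex domains with constant densities.

## 1. Introduction

Let $n\ge2$. A *domain* is a nonempty bounded open subset of $\mathbb R^n$ that equals the interior of its closure. After rescaling, we work under the following hypothesis.

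**(H)** $\Lambda,\Lambda^*$ are domains of diameter at most $1$, and $\mu=f1_\Lambda dx$, $\nu=g1_{\Lambda^*}dy$ are probability measures with $\lambda\le f,g\le1/\lambda$. On the closures, $f$ and $g$ have a nondecreasing modulus of continuity $\omega\le 1/\lambda$ with $\omega(0+)=0$.

Let $T=\nabla u$, with $u$ convex, be Brenier's optimal map from $\mu$ to $\nu$.

### Previous results

Chen, Liu and Wang [CLW2] proved that $u\in C^{2,\beta}(\overline\Lambda)$ if $f,g\in C^\beta$ and $\Lambda,\Lambda^*$ are $C^{1,1}$-small perturbations of $C^{1,1}$ convex domains. The required smallness depends on those convex domains. For continuous densities they obtained $W^{2,p}$, with smallness depending also on $p$.

For *convex* domains, following [C2, CLW1, SY], the best results are these.

- Collins and Tong [CT] proved $u\in C^{1,1-\epsilon}\cap W^{2,p}$ on arbitrary convex domains with Dini densities. They also proved $u\in C^{2,\beta}$ for $C^{1,\beta}$ convex domains with $C^\beta$ densities.
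- Chen, Li and Wang [CLiW] extended the first result to continuous densities.
- Collins, Firester and Tong [CFT] gave criteria for pointwise $C^{1,1}$ regularity at corners.

For *non-convex* domains, the perturbative results require boundaries that are flat at small scales.

- Chen and Figalli [CF] proved boundary $\epsilon$-regularity for $C^2$ boundaries.
- For $C^{1,\beta}$ boundaries, Jhaveri [J] proved $\epsilon$-regularity in $C^{1,\gamma}$, $\gamma<1$. Miura and Otto [MO] proved it in $C^{2,\beta}$ for constant densities.
- Rakshit and Sen [RS] proved a planar stability theorem under $C^{1,\beta}$ perturbations, for constant densities and a convex source.

Lower-order estimates for special non-convex sources appear in [AC, HL].

### New results

For $0<\alpha\le1$ define the *convexity defect*
$$\mathfrak d_\alpha(\Lambda)=\sup\left\{\frac{|\operatorname{conv}E\setminus\Lambda|}{(\operatorname{diam}E)^{n+\alpha}}:\ E\subset\overline\Lambda\text{ compact},\ \operatorname{diam}E>0\right\}.$$
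It vanishes for every convex domain. For $0<r\le1$ put
$$\Theta(r)=\Big[\log\frac er\,\Big(1+\int_r^1\frac{\omega(s)}s\,ds\Big)\Big]^{1/2}.$$
This function is nonincreasing and at least $1$. It satisfies $\Theta(r^2)\le2\Theta(r)$, and $\Theta(r)=o(\log\frac1r)$ as $r\to0$.

We say that $\Lambda$ is $C^{1,\beta}$ *with constant* $L$ if for each $z\in\partial\Lambda$ there is a unit vector $e$ with
$$\{x: x\cdot e>L|x|^{1+\beta}\}\subset\Lambda-z\subset\{x:x\cdot e\ge-L|x|^{1+\beta}\}.\tag{1}$$
Every bounded domain with $C^{1,\beta}$ boundary satisfies this for some $L$.

**Theorem A.** There is $\delta_0=\delta_0(n,\alpha,\lambda,\omega)>0$ such that (H) and $\mathfrak d_\alpha(\Lambda),\mathfrak d_\alpha(\Lambda^*)\le\delta_0$ imply the following.

1. $T$ extends to a homeomorphism $\overline\Lambda\to\overline{\Lambda^*}$, and $|Tx-Tx'|\le re^{C\Theta(r)}$ with $r=|x-x'|$. In particular $u\in C^{1,\gamma}(\overline\Lambda)$ for all $\gamma<1$.
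2. $\|D^2u\|_{L^p(\Lambda)}\le C_p$ for every $p<\infty$.
3. If $f,g$ are Dini continuous, then, with $d(x)=\operatorname{dist}(x,\partial\Lambda)$,
$$|Tx-Tx'|\le r\,e^{C\sqrt{\log(e/r)}},\qquad |D^2u(x)|\le e^{C\sqrt{\log(e/d(x))}}.$$
4. If $0<\beta<1$, both domains are $C^{1,\beta}$ with constant $L$, and $[f]_{C^\beta},[g]_{C^\beta}\le L$, then $u\in C^{2,\beta}(\overline\Lambda)$ and $\|D^2u\|_{C^\beta(\overline\Lambda)}\le C$.

The constants depend only on $n,\alpha,\lambda,\omega$, and additionally on $p$ in (2), on the Dini modulus in (3), and on $\beta,L$ in (4). By symmetry, the same statements hold for $T^{-1}$.

**Theorem B.** For each $n\ge3$ there are convex domains, with constant densities, such that $0\in\partial\Lambda$, $T0=0$, and along some sequence $x_j\to0$ in $\overline\Lambda$,
$$|Tx_j|>|x_j|\exp\big(\sqrt{t_j}/\log^2t_j\big),\qquad t_j=\log(1/|x_j|).$$

Thus the power $1/2$ in part (3) is optimal for $n\ge3$, and Brenier maps between convex bodies need not be log-Lipschitz. The condition $\alpha>0$ cannot be dropped: Jhaveri [J] found discontinuous maps from a square to arbitrarily small Lipschitz perturbations of it.

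**Corollary C.** Assume (H). Theorem A applies if both domains satisfy (a), or both satisfy (b).

(a) $\Lambda=\Phi(O)$, where $O$ is *any* convex domain and $\|D\Phi-\mathrm{Id}\|_{C^{0,\alpha}(\overline O)}\le\delta_1(n,\alpha,\lambda,\omega)$.

(b) $\Lambda$ is $C^{1,\beta}$ with constant $L$, and $|\operatorname{conv}\overline\Lambda\setminus\Lambda|\le\delta_2(n,\beta,L,\lambda,\omega)$.

*Proof.* Let $E\subset\overline\Lambda$ be compact with diameter $r$.

(a) We may assume $\delta_1\le1/2$. Then $P=\operatorname{conv}\Phi^{-1}(E)$ has diameter at most $2r$. Let $\ell$ be the affine Taylor polynomial of $\Phi$ at a point of $P$, and let $s=\delta_1(2r)^{1+\alpha}$. The convex set $\ell(P)+\overline B_s$ contains $\Phi(P)$, and hence $\operatorname{conv}E$. Steiner's formula and a comparison of Jacobians give
$$|\operatorname{conv}E\setminus\Lambda|\le|\ell(P)+\overline B_s|-|\Phi(P)|\le C_n\delta_1r^{n+\alpha}.$$

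(b) If $\operatorname{conv}E\not\subset\Lambda$, it contains some $z\in\partial\Lambda$. By (1), $\operatorname{conv}E\setminus\Lambda$ lies in $\overline B_r(z)\cap\{|(x-z)\cdot e|\le Lr^{1+\beta}\}$. Its volume is therefore at most $\min(C_nLr^{n+\beta},\delta_2)$. So $\mathfrak d_{\beta/2}(\Lambda)$ is as small as we wish when $\delta_2$ is small. ∎

Corollary C(a) contains both main theorems of [CLW2] and improves them in four ways.

- $C^{1,1}$ closeness becomes $C^{1,\alpha}$ closeness, for any $\alpha>0$.
- $C^{2,\beta}$ regularity requires only $C^{1,\beta}$ boundaries.
- $W^{2,p}$ regularity requires no boundary smoothness.
- One threshold serves all $p$ and all convex reference domains, subject only to (H).

Theorem A also contains the results of [CT, CLiW] quoted above, and its proof does not use them. To my knowledge, part (3) and Theorem B are new even for convex domains.

**Method.** The idea of a monotone volume ratio is due to Collins and Tong [CT]. The observation that density errors need only be small on average over scales is from [CLiW]. We introduce a different monotone quantity, whose derivative involves only first derivatives of the potentials. It can therefore be used before $T$ is known to be continuous. A weighted version controls the diameters of sections directly.

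## 2. Sections

We write $A\approx B$ for $cB\le A\le CB$. In this section and in Lemma 3, constants depend only on $n,\lambda$. Let $\delta=\max(\mathfrak d_\alpha(\Lambda),\mathfrak d_\alpha(\Lambda^*))$, $\Omega=\operatorname{conv}\overline\Lambda$ and $\Omega^*=\operatorname{conv}\overline{\Lambda^*}$. Note that $|\Lambda|,|\Lambda^*|\ge\lambda$.

Let $\pi$ be the optimal plan. Its support $\Gamma$ projects onto $\overline\Lambda$ and onto $\overline{\Lambda^*}$. By Kantorovich duality and Brenier's theorem [V, Ch. 2], we may choose potentials satisfying, on $\mathbb R^n$,
$$u(x)=\max_{y\in\Omega^*}(x\cdot y-v(y)),\qquad v(y)=\max_{x\in\Omega}(x\cdot y-u(x)).$$
The function $G(x,y)=u(x)+v(y)-x\cdot y$ vanishes on $\Gamma$. It is convex and $1$-Lipschitz in each variable on $\Omega\times\Omega^*$, and $0\le G\le1$ there. For $\pi$-a.e. $(x,y)$ we have $y=\nabla u(x)$ and $x=\nabla v(y)$.

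The first lemma is a form of Caffarelli's duality of sections [C2] that tolerates missing mass.

**Lemma 1.** Let $h>0$ and $G(x_1,y_1)\le h/2$. Let $X\ni x_1$ and $Y\ni y_1$ be compact convex sets with
$$\{x\in\overline\Lambda:G(x,y_1)\le h\}\subset X\subset\{x\in\Omega:G(x,y_1)\le h\},$$
$$\{y\in\overline{\Lambda^*}:G(x_1,y)\le h\}\subset Y\subset\{y\in\Omega^*:G(x_1,y)\le h\}.$$
Suppose $V=|X|+|Y|>0$ and $|X\setminus\Lambda|+|Y\setminus\Lambda^*|\le 6^{-n}V/4$. Then $|X|\approx|Y|\approx V\le Ch^{n/2}$, and
$$|(x-x')\cdot(y-y')|\le Ch\qquad(x,x'\in X,\ y,y'\in Y).\tag{2}$$

*Proof.* By symmetry assume $|X|\ge|Y|$. Fix $x,x'\in X$ and put
$$e=x-x',\qquad Z=\tfrac23x_1+\tfrac1{12}(x+x')+\tfrac16X.$$
Then $Z\pm e/12\subset X$, and each $z\in Z$ has the form $\frac23x_1+\frac13\bar z$ with $\bar z\in X$.

Let $(z,y)\in\Gamma$ with $z\in Z$. The affine function $\ell=G(\cdot,y_1)-G(\cdot,y)$ has gradient $y-y_1$. It satisfies $\ell(z)\ge0$, and $\ell\le h$ on $X$. Hence $|e\cdot(y-y_1)|\le12h$ and $\ell(x_1)\ge-h/2$. The latter gives $G(x_1,y)\le h$. Thus $y$ lies in $Y'=\{y\in Y:|e\cdot(y-y_1)|\le12h\}$, and
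$$|Y'|\ge\lambda\nu(Y')\ge\lambda\mu(Z)\ge\lambda^2(6^{-n}|X|-|X\setminus\Lambda|)\ge cV.$$
In particular $|Y|\approx V$.

A hyperplane section of $Y$ has area at most $n|Y|$ divided by the width of $Y$ in the normal direction. So $|Y'|\operatorname{osc}_Y(e\cdot y)\le24nh|Y|$, which proves (2).

By John's lemma, after a unimodular change of $x$ and the dual change of $y$, the set $X$ contains a ball of radius $c|X|^{1/n}$. Then (2) gives $|X||Y|\le Ch^n$. ∎

Fix any *base point* in $\Gamma$. Translate it to $(0,0)$ and normalize the potentials so that $u(0)=v(0)=0$. Then $u=G(\cdot,0)\ge0$ and $v=G(0,\cdot)\ge0$. For $0<h\le1$ set
$$S_h=\{x\in\overline\Lambda:u\le h\},\qquad K_h=\operatorname{conv}S_h,$$
and define $S_h^*,K_h^*$ likewise using $v$. Put
$$R(h)=\max_{z\in K_h\cup K_h^*}|z|,\qquad V(h)=|K_h|+|K_h^*|,\qquad N(h)=|K_h\setminus\Lambda|+|K_h^*\setminus\Lambda^*|.$$
Both hulls have interior points, and $N\le2\delta(2R)^{n+\alpha}$. All estimates below are uniform in the base point.

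**Lemma 2.** There are $c_0>0$, $C_0\ge1$ and $\gamma\in(0,\frac14]$ such that $R(h)\le C_0h^\gamma$ whenever $\delta\le c_0h^n$.

*Proof.* If $s\ge h$ and $G(x_1,y_1)\le s/2$, then $\{x\in\Omega:G(x,y_1)\le s\}$ contains $x_1+\frac h2(\Omega-x_1)$. Also $|\Omega\setminus\Lambda|,|\Omega^*\setminus\Lambda^*|\le\delta$. So for small $c_0$, Lemma 1 applies at height $s$ to the full sublevel sets in $\Omega,\Omega^*$.

Let $(x,y)\in\Omega\times\Omega^*$ with $G(x,y)=0$. Take $(x_1,y_1)=(x,0)$ and $s=2u(x)+h$. Then $0,x\in X$ and $0,y\in Y$, so $x\cdot y\le C_1(u(x)+h)$ with $C_1\ge2$. Substituting $u(x)=x\cdot y-v(y)$ gives
$$x\cdot y\ge q\,(v(y)-h),\qquad q=C_1/(C_1-1)>1.$$
Every $y\in\Omega^*$ has such an $x$, and $x\in\partial v(y)$. It follows that $\tau^{-q}(v(\tau y)-h)$ is nondecreasing in $\tau\in(0,1]$. Hence $v\le2h$ on $h^{1/q}\Omega^*$.

Every width of $\Omega^*$ is at least $c$. So (2), at $(0,0)$ and height $2h$, gives $h^{1/q}|x|\le Ch$ for $x\in K_h$. The argument for $K_h^*$ is the same. ∎

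## 3. A first-order monotonicity formula

Call $h$ *good* if $N(h)\le\epsilon_1V(h)$, where $\epsilon_1=\epsilon_1(n,\lambda)\le6^{-n}/4$ is fixed in the next proof. At a good height, Lemma 1 applies to $K_h,K_h^*$.

Let $\rho,\rho^*$ be seminorms on $\mathbb R^n$, not both zero, and put
$$R_\rho(h)=\max\{\max_{K_h}\rho,\ \max_{K_h^*}\rho^*\}.$$
Write $h=e^{-t}$, $a=u(x)/h$, $b=v(y)/h$ and $\phi(s)=(1-s)_+^2$. On $\Gamma$ we have $a+b=x\cdot y/h$. Define
$$\mathcal D=\int m\,d\pi,\qquad m=(a-b)(\phi'(a)-\phi'(b))\ge0.$$

**Lemma 3.** Suppose $e^{-t}$ is good for all $t\in[0,t_1]$, and $\omega(R)+N/V\le\kappa(t)$ at these heights, with $\kappa$ integrable. Put $\mathcal E=1+\int_0^{t_1}\kappa$. Then
$$V(e^{-t_1})\ge e^{-nt_1/2-C\mathcal E},\qquad\int_0^{t_1}\frac{\mathcal D}V\,dt\le C\mathcal E,$$
and for $0\le t_0\le t_1$,
$$\log\frac{R_\rho(e^{-t_1})}{R_\rho(e^{-t_0})}\le-\frac{t_1-t_0}2+C\mathcal E+C\sqrt{(t_1-t_0)\mathcal E}.$$

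*Proof.* Set
$$I=\int[\phi(a)+\phi(b)]\,d\pi,\qquad J=\int[\rho(x)\phi(a)+\rho^*(y)\phi(b)]\,d\pi.$$

*Step 1: $I\approx V$ and $J\approx R_\rho V$.* The upper bounds are clear. By symmetry suppose $R_\rho=\rho(\bar x)$ with $\bar x\in K_h$. On $Z=\frac13\bar x+\frac16K_h\subset\frac12K_h$ we have $a\le\frac12$ and $\rho\ge R_\rho/6$. For small $\epsilon_1$, $\mu(Z)\ge\lambda(6^{-n}|K_h|-N)\ge cV$. This gives both lower bounds.

*Step 2: derivatives.* The functions $W=\log(h^{-n/2}I)$ and $W_\rho=\log(h^{-(n+1)/2}J)$ are $C^1$ in $t$. Using $\dot a=a$ and $2a=(a+b)+(a-b)$, and likewise for $b$, we find
$$2\dot W=(\mathcal B+\mathcal D)/I,\qquad2\dot W_\rho=(\mathcal B_\rho+\mathcal D_\rho)/J,$$
where
$$\begin{aligned}
\mathcal B&=\int\Big([n\phi(a)+(a+b)\phi'(a)]+[n\phi(b)+(a+b)\phi'(b)]\Big)d\pi,\\
\mathcal B_\rho&=\int\Big(\rho(x)[(n+1)\phi(a)+(a+b)\phi'(a)]+\rho^*(y)[(n+1)\phi(b)+(a+b)\phi'(b)]\Big)d\pi,\\
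\mathcal D_\rho&=\int(a-b)\big(\rho(x)\phi'(a)-\rho^*(y)\phi'(b)\big)\,d\pi.
\end{aligned}$$

*Step 3: the terms $\mathcal B$ and $\mathcal B_\rho$.* Let $\zeta=1$ or $\zeta=1-\rho/R_\rho$, and put
$$\Xi=\operatorname{div}\big(x\,\zeta\,\phi(u/h)\big)=(n\zeta+x\cdot\nabla\zeta)\phi(u/h)+\zeta\,\phi'(u/h)\,\frac{x\cdot\nabla u}h.$$
The vector field is Lipschitz on $K_h$. Since $K_h$ is convex and contains $0$, the divergence theorem gives $\int_{K_h}\Xi\ge0$.

On $K_h$ we have $0\le\zeta\le1$, $x\cdot\nabla\zeta\le0$ and $x\cdot\nabla u\ge0$, so $\Xi\le n$. Consequently
$$\int_{K_h}|\Xi|\le2n|K_h|,\qquad\int_{K_h\cap\Lambda}\Xi\ge-nN.$$
As $\Xi=0$ on $\Lambda\setminus K_h$, we obtain
$$\int\Xi\,d\mu\ge-nf(0)N-2n\,\omega(R)|K_h|\ge-C\kappa I.$$
Add the corresponding inequality for $v$, and use $x\cdot\nabla\rho=\rho$. The two choices of $\zeta$ give
$$\mathcal B+C_2\kappa I\ge0,\qquad\mathcal B_\rho\le R_\rho(\mathcal B+C_2\kappa I).$$
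Therefore $P:=2\dot W+C_2\kappa$ satisfies
$$P\ge\mathcal D/I\ge0,\qquad\mathcal B_\rho\le R_\rho IP.\tag{3}$$

*Step 4: the term $\mathcal D_\rho$.* If $a<1\le b$, then $|(a-b)\phi'(a)|=m$. If $a,b<1$, then $|(a-b)\phi'(a)|\le2|a-b|=\sqrt{2m}$. If $a\ge1$, this expression vanishes. The same holds with $a$ and $b$ exchanged. By Cauchy–Schwarz,
$$\mathcal D_\rho\le CR_\rho(\mathcal D+\sqrt{\mathcal DV}).$$
With (3) and Step 1, this gives $\dot W_\rho\le C(P+\sqrt P)$.

*Step 5: integration.* We have $W(0)\ge-C$ because $V(1)\ge\lambda$, and $W\le C$ by Lemma 1. Hence $\int_0^{t_1}P\le C\mathcal E$. Together with (3), which also gives $\dot W\ge-C_2\kappa/2$, this proves the first two claims.

By Step 1, $\log(h^{-1/2}R_\rho)=W_\rho-W+O(1)$. Integrating $\dot W_\rho-\dot W\le C(P+\sqrt P+\kappa)$ over $[t_0,t_1]$ and using Cauchy–Schwarz proves the third claim. ∎

From now on, constants have the dependence stated in Theorem A.

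**Proposition 4.** If $\delta\le\delta_0(n,\alpha,\lambda,\omega)$, then every $h\in(0,1]$ is good, and
$$R(h)\le h^{1/2}e^{C\Theta(h)},\qquad V(h)\ge h^{n/2}e^{-C\Theta(h)}.\tag{4}$$
If moreover $f,g$ are Dini continuous, then (4) holds with $\sqrt{\log(e/h)}$ in place of $\Theta(h)$, and
$$V(h)\approx h^{n/2},\qquad\int_0^\infty\frac{\mathcal D}V\,dt\le C,\qquad R_\rho(sh)\le Cs^{1/3}R_\rho(h)\quad(0<s,h\le1).\tag{5}$$

*Proof.* We show by induction on $k\ge0$ that, for all $h\in[e^{-k},1]$,
$$R(h)\le C_0h^\gamma,\qquad N(h)\le\epsilon_1h^{\alpha/4}V(h).\tag{6}$$
For $k=0$ this holds when $\delta$ is small.

Assume it for $k$, and let $h=e^{-k}$. Apply Lemma 3 with Euclidean norms and
$$\kappa(t)=\omega(C_0e^{-\gamma t})+e^{-\alpha t/4}.$$
A change of variables gives $\mathcal E\le C(1+\int_h^1\omega(s)\,ds/s)\le C\log(e/h)$. Thus $\mathcal E+\sqrt{k\mathcal E}\le C\Theta(h)$. So (4) holds at $h$, with a constant $C_3$ independent of $k$ and $\delta$.

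Let $h'\in[h/e,h]$. Since $\Lambda\cap e^{-1}K_h\subset S_{h'}$, and likewise for the target, $V(h')\ge e^{-n}V(h)-N(h)\ge cV(h)$. Using $\Theta(h)=o(\log\frac1h)$, we get
$$\frac{N(h')}{V(h')}\le C\delta\,\frac{R(h)^{n+\alpha}}{V(h)}\le C\delta\, h^{\alpha/2}e^{(n+2)C_3\Theta(h)}\le C\delta\,(h')^{\alpha/4}.$$
For small $\delta$ this is the second inequality of (6) at $h'$.

Choose $h_1>0$ such that $s^{1/2}e^{C_3\Theta(s)}\le(s/e)^\gamma$ for $s\le h_1$. If $h\le h_1$, the first inequality of (6) at $h'$ follows from $R(h')\le R(h)$. If $h>h_1$, it follows from Lemma 2, provided $\delta\le c_0(h_1/e)^n$. This completes the induction, and Lemma 3 now gives (4) for every $h$.

Once (6) is known, Lemma 3 can be applied again with any modulus of continuity of $f,g$. A Dini modulus gives $\mathcal E\le C$ for all $t_1$, and the remaining claims follow. ∎

## 4. Proof of Theorem A, parts (1)–(3)

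**Continuity.** Take any two points of $\Gamma$. Use one as the base point and call the other $(x,y)$. Then $u(x)+v(y)=x\cdot y$. Since $R(0+)=0$,
$$x\cdot y>0\quad\text{unless }x=y=0.\tag{7}$$
So $\Gamma$ is the graph of a bijection $T:\overline\Lambda\to\overline{\Lambda^*}$.

If $|y|\ge|x|=r>0$, apply (4) with $h=|x||y|\ge r^2$. This gives $|y|^2\le|x||y|e^{C\Theta(r)}$. Together with the symmetric statement, this proves part (1) and the first estimate of part (3).

By invariance of domain, $T(\Lambda)=\Lambda^*$ and $T(\partial\Lambda)=\partial\Lambda^*$. In $\Lambda$, the function $u$ is $C^1$ and is an Alexandrov solution of
$$\det D^2u=F:=f/(g\circ T).$$
The function $F$ has modulus of continuity $C\omega(C\sqrt r)$. It is Dini continuous if $f,g$ are.

We use the following standard interior estimates [C1, JW], [F, Ch. 4].

**(Int)** Let $B_1\subset S\subset B_n$ be open and convex. Let $U$ be a convex Alexandrov solution of $\det D^2U=F$ in $S$, with $U=0$ on $\partial S$ and $\lambda^2\le F\le\lambda^{-2}$. Then $|\min U|\approx1$. On $\{U\le\frac12\min U\}$, the Hessian $D^2U$ is bounded:

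- in $L^p$, in terms of $p$ and a modulus of continuity of $F$;
- in $C^0$, in terms of a Dini modulus of $F$;
- in $C^\beta$, in terms of $\|F\|_{C^\beta}$.

**Local Hessian bounds.** Take as base point $(x_0,Tx_0)$ with $x_0\in\Lambda$, and let $d=d(x_0)$. Choose $h=cd^4$, so that $R(h)\le d/2$. By convexity, $S=\{x\in\mathbb R^n:u<h\}$ lies in $\overline B_{R(h)}$.

If $u(x)=h/2$, then $|x|\ge h/2$ and $h/2\le x\cdot Tx\le|x|^2e^{C\Theta(|x|)}$. Hence $\{u\le h/2\}$ contains the ball about $x_0$ of radius $r_d=h^{1/2}e^{-C\Theta(d)}$.

Let $x=z+A\tilde x$ normalize $S$ by John's lemma. Then $\|A\|\le1$ and $\|A^{-1}\|\le n/r_d$. Apply (Int) to $U(\tilde x)=|\det A|^{-2/n}(u(x)-h)$. The modulus of continuity of the right-hand side has not increased. We get $|\det A|^{2/n}\approx h$, and so $|D^2u|\le e^{C\Theta(d)}|D^2U|$. Therefore
$$\frac1{|B_{r_d}|}\int_{B_{r_d}(x_0)}|D^2u|^p\le C_p\,e^{Cp\,\Theta(d)}\qquad(p\ge1).\tag{8}$$
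In the Dini case, the same argument gives the second estimate of part (3).

**The boundary layer.** We claim that, after decreasing $\delta_0$,
$$|\{x\in\Lambda:d(x)<s\}|\le Cs^{\alpha/(n+\alpha)}.\tag{9}$$

For $z\in\overline\Lambda$ let $\vartheta(z,r)=|\Lambda\cap B_r(z)|/|B_r|$. Shrinking $\operatorname{conv}(\overline\Lambda\cap\overline B_r(z))$ by the factor $\frac12$ about $z$ shows that
$$\vartheta(z,r/2)\ge\vartheta(z,r)-C\delta r^\alpha.$$
If $\overline\Lambda$ has an exterior tangent ball at $z$, iteration gives $\vartheta(z,r)\le\frac12+C\delta\le\frac34$ for $r\le1$. Such points are dense in $\partial\Lambda$, because $\Lambda=\operatorname{int}\overline\Lambda$. So the bound holds on all of $\partial\Lambda$.

Let $s=r^{1+\alpha/n}\le1$, and cover $\overline\Lambda$ by $Cr^{-n}$ closed cubes $Q$ of side $r$. The set $K=\operatorname{conv}(\overline\Lambda\cap Q)$ contains no ball $B_s(z)$ with $z\in\partial\Lambda$. Otherwise $\frac14|B_s|\le\delta(\sqrt n\,r)^{n+\alpha}$, which is false for small $\delta$. Thus $\{x\in\Lambda\cap Q:d(x)<s\}$ lies in $K$ within distance $2s$ of $\partial K$, and has volume at most $Csr^{n-1}$. Summing over $Q$ proves (9).

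Finally, in the spirit of [S], cover $\{2^{-j-1}<d\le2^{-j}\}$ by balls from (8) with bounded overlap. These balls lie in $\{x\in\Lambda: d(x)<2^{1-j}\}$. Hence
$$\int_\Lambda|D^2u|^p\le C_p\sum_{j\ge0}e^{Cp\,\Theta(2^{-j})}\,2^{-j\alpha/(n+\alpha)}.$$
The series converges for every $p$, since $\Theta(2^{-j})=o(j)$. This proves part (2). ∎

## 5. Proof of Theorem A, part (4)

In this section we replace $u$ and $v$ by
$$\max_{y\in\overline{\Lambda^*}}(x\cdot y-v(y))\quad\text{and}\quad\max_{x\in\overline\Lambda}(x\cdot y-u(x)).$$
Their values on $\overline\Lambda$ and $\overline{\Lambda^*}$, respectively, do not change.

We consider affine rescalings of the problem. These preserve convexity of the potentials, the relations $T_\#\mu=\nu$, $Tx\in\partial u(x)$ and $x\in\partial v(Tx)$, and the inequality $G\ge0$ on $\overline\Lambda\times\overline{\Lambda^*}$, with equality on the graph of $T$.

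### 5.1. Improvement of flatness

A rescaled problem is *$(\epsilon,\sigma)$-flat* if the following conditions hold, together with their analogues for $\Lambda^*,g,v,T^{-1}$.

- **(F1)** $B_6\cap\{x_n>\sigma\}\subset\Lambda\cap B_6\subset\{x_n\ge-\sigma\}$, and $|f-1|\le\sigma$ on $\Lambda\cap B_6$.
- **(F2)** $|u-\frac12|x|^2|\le\epsilon$ on $\overline\Lambda\cap B_6$.
- **(F3)** $T(\overline\Lambda\cap B_4)\subset B_5$.

Reflection and harmonic approximation were used in this setting in [CF] and [MO]. Here the approximation comes from a comparison between $u$ and $v$.

**Lemma 5.** Suppose the problem is $(\epsilon,\sigma)$-flat with $0<\sigma\le\epsilon<1/400$. Put $w=u-\frac12|x|^2$, $w^*=v-\frac12|y|^2$ and $\eta=\epsilon^{3/2}+\sigma$.

Then $T$ and $T^{-1}$ move points of $B_4$ by at most $10\sqrt\epsilon$. Moreover, there is a harmonic function $H$, even in $x_n$, with $\|H\|_{C^3(B_1)}\le C_n\epsilon$ and
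$$|w-H|\le C_n\eta\ \text{ on }\overline\Lambda\cap B_1,\qquad|w^*+H|\le C_n\eta\ \text{ on }\overline{\Lambda^*}\cap B_1.$$

*Proof.* Let $x\in\overline\Lambda\cap B_4$, $y=Tx$ and $z\in B_{\sqrt\epsilon}(3\sqrt\epsilon\,e_n)$. Then $x+z\in\Lambda\cap B_6$ and $y+z\in\Lambda^*\cap B_6$. The subgradient inequalities for $u$ and $v$ give
$$|(y-x)\cdot z|\le\tfrac12|z|^2+2\epsilon\le10\epsilon.$$
Hence $|y-x|\le10\sqrt\epsilon$. The argument for $T^{-1}$ is the same.

For $x\in B_3$ put $\hat x=(x',|x_n|+\sigma)$ and
$$\varphi(x)=u(\hat x)+\sigma|x_n|-(\tfrac12-\sigma)|x|^2.$$
Define $\varphi^*$ likewise using $v$.

Since $\partial_nu\ge-\sigma$ in $\Lambda\cap B_4$, the function $u(\hat x)+\sigma|x_n|$ is convex. Its Hessian has determinant at least $1-2\sigma$ almost everywhere. So its distributional Laplacian is at least $n(1-2\sigma)$. Thus $\varphi$ and $\varphi^*$ are subharmonic. Also $\varphi+\varphi^*\ge0$, because $u(\hat x)+v(\hat x)\ge|\hat x|^2\ge|x|^2$.

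We have $|\varphi|\le C\epsilon$. By (F3), $u$ is $5$-Lipschitz on $\overline\Lambda\cap B_4$, so $|\varphi-w|\le C\sigma$ on $\overline\Lambda\cap B_3$. The same bounds hold for $\varphi^*$ and $w^*$.

Let $\zeta\ge0$ be a radial cutoff, equal to $1$ on $B_2$ and supported in $B_{5/2}$. Since $w(x)+w^*(Tx)=-\frac12|Tx-x|^2\le0$,
$$\int\zeta w^*\,d\nu\le-\int\zeta(Tx)\,w(x)\,d\mu\le-\int\zeta w\,d\mu+C\epsilon^{3/2}.$$
By (F1), $\int\zeta w\,d\mu=\frac12\int\zeta\varphi+O(\sigma)$, and similarly for $w^*$. Hence $\int_{B_2}(\varphi+\varphi^*)\le C\eta$.

Choose $r\in(\frac32,2)$ with $\int_{\partial B_r}(\varphi+\varphi^*)\le C\eta$. Let $H,H^*$ be harmonic in $B_r$ with boundary values $\varphi,\varphi^*$. By the Poisson formula, on $B_1$,
$$(H-\varphi)+(H^*-\varphi^*)+(\varphi+\varphi^*)=H+H^*\le C\eta.$$
All three terms on the left are nonnegative, so each is at most $C\eta$. Finally, $H$ is even in $x_n$ and $|H|\le C\epsilon$, which gives the $C^3$ bound. ∎

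**Lemma 6.** There are $\bar\epsilon,\bar L>0$, depending only on $n,\beta$, with the following property. Suppose that:

- $T0=0$, and both domains satisfy (1) at $z=0$ with $e=e_n$ and constant $\bar L$;
- $|f(x)-1|\le\bar L|x|^\beta$ and $|g(y)-1|\le\bar L|y|^\beta$;
- (F2), (F3) and their analogues hold with $\epsilon=\bar\epsilon$.

Then $|u-q|\le C|x|^{2+\beta}$ on $\overline\Lambda\cap B_1$, for a quadratic polynomial $q$ with $\det D^2q=1$ and $\frac14\mathrm{Id}\le D^2q\le4\,\mathrm{Id}$.

*Proof.* Consider first any $(\epsilon,\sigma)$-flat problem with $\sigma\le\epsilon\le c\theta^2$, where $\theta\le1/20$. With $H$ from Lemma 5, put $\tau=\nabla H(0)$ and $Q=\exp(-\frac12D^2H(0))$. Then $\tau_n=0$, $\det Q=1$, and $|\tau|+\|Q-\mathrm{Id}\|\le C\epsilon$. Also $Q$ is block diagonal for $\mathbb R^{n-1}\times\mathbb R$. Rescale by
$$\tilde u(x)=\frac{u(\theta Qx)-H(0)-\theta\,\tau\cdot Qx}{\theta^2},\qquad\tilde v(y)=\frac{v(\tau+\theta Q^{-1}y)+H(0)}{\theta^2}.$$
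The new densities are $f(\theta Qx)$ and $g(\tau+\theta Q^{-1}y)$.

We have $Q^{\pm1}(\mathrm{Id}\pm D^2H(0))Q^{\pm1}=\mathrm{Id}+O(\epsilon^2)$ and $H(\tau+z)=H(z)+O(\epsilon^2)$. Taylor expansion of $H$ therefore shows that both new potentials satisfy (F2) with
$$\epsilon'=C_4\big(\theta\epsilon+\theta^{-2}(\epsilon^{3/2}+\sigma)\big).$$
The new map and its inverse move points of $B_4$ by at most $C\sqrt\epsilon/\theta<1$. So (F3) persists.

Choose $\theta$, then $\bar\epsilon\le c\theta^2$, then $\bar\sigma\le\bar\epsilon$, so that each of $C_4\theta$, $C_4\theta^{-2}\sqrt{\bar\epsilon}$ and $C_4\theta^{-2}\bar\sigma/\bar\epsilon$ is at most $\theta^\beta/3$. We claim that the $k$-th iterate is $(\bar\epsilon\theta^{k\beta},\bar\sigma\theta^{k\beta})$-flat. Inductively, only (F1) remains to be checked.

The $k$-th variables $\tilde x,\tilde y$ are given by
$$x=\theta^kP_k\tilde x,\qquad y=y_k+\theta^kP_k^{-\mathsf T}\tilde y.$$
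Here $y_k\cdot e_n=0$, and $P_k$ is the product of the successive matrices $Q$. For small $\bar\epsilon$ we have $\|P_k^{\pm1}\|\le2$. Since $T0=0$, condition (F3) gives $|y_k|\le10\theta^k$. So both copies of $B_6$ correspond to subsets of $B_{22\theta^k}$. Thus (F1) holds with $\sigma=C\bar L\theta^{k\beta}$, and the claim follows for small $\bar L$.

We obtain quadratic polynomials $q_k$ with $D^2q_k=(P_kP_k^{\mathsf T})^{-1}$ and $|u-q_k|\le\theta^{k(2+\beta)}$ on $\overline\Lambda\cap B_{\theta^k}$. This set contains a ball of radius $\theta^k/4$. Hence
$$|D^i(q_{k+1}-q_k)(0)|\le C\theta^{k(2+\beta-i)},\qquad i=0,1,2.$$
Take $q=\lim q_k$. ∎

### 5.2. Reaching a flat scale

Take the base point in $\partial\Lambda\times\partial\Lambda^*$. If $|\det A|^2=h^ng(0)/f(0)$, the *$(A,h)$-rescaling* has domains $A^{-1}\Lambda$ and $h^{-1}A^{\mathsf T}\Lambda^*$, and
$$\tilde u(x)=\frac{u(Ax)}h,\quad\tilde v(y)=\frac{v(hA^{-\mathsf T}y)}h,\quad\tilde f(x)=\frac{f(Ax)}{f(0)},\quad\tilde g(y)=\frac{g(hA^{-\mathsf T}y)}{g(0)}.$$

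**Lemma 7.** There is $h>0$, depending only on the data, such that at every boundary base point some $(A,h)$-rescaling with $\|A^{\pm1}\|\le1/h$ satisfies the hypotheses of Lemma 6.

*Proof.* Suppose this fails for a sequence $h=h_j\to0$, with problems having the same data and with boundary base points.

By (5) and John's lemma, we can choose $A$ with the required determinant so that $A^{-1}K_h$ lies in $B_C$ and contains a ball of radius $c$. By (2) and (5), the same is true of $h^{-1}A^{\mathsf T}K_h^*$. Then (4) gives
$$\|h^{-1/2}A\|+\|h^{1/2}A^{-1}\|\le e^{C\Theta(h)}=h^{-o(1)}.$$
The rescaled source satisfies (1) at $0$ with constant $L\|A\|^{1+\beta}\|A^{-1}\|\to0$. Likewise the constant for the target tends to $0$, as do the $C^\beta$ seminorms of $\tilde f,\tilde g$. Along a subsequence, the domains converge to half-spaces $\mathbb H=\{x\cdot e>0\}$ and $\mathbb H^*=\{y\cdot e^*>0\}$.

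*Growth.* Let $x\in\overline\Lambda$ with $u(x)=sh$ and $s\ge1$. Use the seminorms $\rho=0$ and $\rho^*(y)=|x\cdot y|$. By (2), $R_\rho(sh)\le Csh$. Then (5) gives $R_\rho(h)\le Cs^{2/3}h$, so $|A^{-1}x|\le Cs^{2/3}$. With the symmetric argument, on the closed rescaled domains we have
$$\tilde u(x)\ge c|x|^{3/2}-1,\qquad\tilde v(y)\ge c|y|^{3/2}-1.\tag{10}$$
Consequently $0\le\tilde u,\tilde v\le C(1+|\cdot|^3)$ on $\mathbb R^n$. On the graph of $\tilde T$ we get $|y|\le C(1+|x|^2)$ and $|x|\le C(1+|y|^2)$.

Pass to locally uniform limits $u_\infty,v_\infty$. Then $\tilde T\to\nabla u_\infty$ a.e. in $\mathbb H$. By the bounds on the graph and dominated convergence, $\nabla u_\infty$ pushes Lebesgue measure on $\mathbb H$ to Lebesgue measure on $\mathbb H^*$.

*Obliqueness.* We have $e^*\cdot\nabla u_\infty\ge0$ a.e. in $\mathbb H$. If $e\cdot e^*\le0$, the ray $\{e-se^*:s\ge0\}$ lies in $\mathbb H$ and $u_\infty$ is nonincreasing along it. This contradicts (10), so $e\cdot e^*>0$.

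For large $j$, take a unimodular $Q$ that maps the tangent plane of the rescaled source to $e_n^\perp$, and maps the inner normal of the rescaled target to a positive multiple of $e_n$. Since $e\cdot e^*>0$, we can keep $\|Q^{\pm1}\|$ bounded. After the change $(x,y)\mapsto(Qx,Q^{-\mathsf T}y)$ and passage to a subsequence, both inner normals equal $e_n$ for every $j$.

*Identification of the limit.* Since $\partial_nu_\infty\ge0$ in $\mathbb H$, the function $U(x)=u_\infty(x',|x_n|)$ is convex. Its gradient preserves Lebesgue measure on $\mathbb R^n$. The vectors that are subgradients at two distinct points form a null set. So for Borel $E$,
$$|\partial U(E)|=|(\nabla U)^{-1}(\partial U(E))|=|E|.$$
By the Jörgens–Calabi–Pogorelov theorem, an entire convex Alexandrov solution of $\det D^2U=1$ is a quadratic polynomial [F, Ch. 4].

Here $U\ge0=U(0)$, and $U$ is even in $x_n$. After a fixed block diagonal unimodular change, $U=\frac12|x|^2$. Passing to the limit in $G(x,\tilde Tx)=0$ shows that also $v_\infty=\frac12|y|^2$ on $\overline{\mathbb H}$.

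Any limit $(x,y)$ of graph points then satisfies $\frac12|x|^2+\frac12|y|^2=x\cdot y$, that is, $x=y$. So (F2), (F3) and all other hypotheses of Lemma 6 hold for large $j$. This is a contradiction. ∎

### 5.3. Conclusion

By Lemmas 6 and 7, each $z\in\partial\Lambda$ has a quadratic polynomial $q_z$ with
$$c\,\mathrm{Id}\le D^2q_z\le C\,\mathrm{Id},\qquad\det D^2q_z=F(z),\qquad|u-q_z|\le C|x-z|^{2+\beta}\ \text{ on }\overline\Lambda.$$
Comparing two such expansions on a ball of radius $c|z-z'|$ in $\Lambda\cap B_{|z-z'|}(z)$ gives
$$|D^2q_z-D^2q_{z'}|\le C|z-z'|^\beta.\tag{11}$$

Let $x_0\in\Lambda$ with $d=d(x_0)$ small. Let $z$ be a nearest boundary point, and let $\ell$ be the tangent affine function of $q_z$ at $x_0$. Put
$$U(x)=d^{-2}(u-\ell)(x_0+dx),\qquad q(x)=\tfrac12x\cdot D^2q_z\,x.$$
Then $|U-q|\le Cd^\beta$ on $B_1$. So $U$ has a sublevel set in $B_{1/2}$ that is comparable to a ball of fixed size, and (Int) applies in a fixed neighbourhood of $0$.

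By part (1), $F\in C^{\beta/2}$. Hence $|D^2u(x_0)|\le C$. Points with $d\ge c$ are covered by the interior argument of §4. Thus $D^2u$ is bounded in $\Lambda$, and $F$ is uniformly $C^\beta$ on closed balls contained in $\overline\Lambda$. Applying (Int) again gives $\|U\|_{C^{2,\beta}(B_c)}\le C$.

The difference $U-q$ satisfies
$$a^{ij}(U-q)_{ij}=F(x_0+dx)-F(z),\qquad(a^{ij})=\int_0^1\operatorname{cof}\big(sD^2U+(1-s)D^2q\big)\,ds.$$
This equation is uniformly elliptic with uniformly $C^\beta$ coefficients. Its right-hand side has $C^\beta$ norm at most $Cd^\beta$. The interior Schauder estimate gives
$$|D^2u(x_0)-D^2q_z|\le Cd^\beta,\qquad[D^2u]_{C^\beta(B_{cd}(x_0))}\le C.\tag{12}$$
For $d\ge c$, (12) follows directly from (Int) as in §4.

Let $x,x'\in\Lambda$. If $|x-x'|<c\max(d(x),d(x'))$, use the second bound in (12). Otherwise use the first bound together with (11). In both cases $|D^2u(x)-D^2u(x')|\le C|x-x'|^\beta$. ∎

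## 6. Proof of Theorem B

It suffices to treat $n=3$, since we can take products with a cube. We perturb a circular cone so that it loses a linear symmetry very slowly. The flux identity below is related in spirit to the moment map obstruction of [CFT].

**The domains.** Define $\chi$ by
$$\chi(0)=0,\qquad\chi'(s)=\frac{c_*}{\langle s\rangle\log^2\langle s\rangle},\qquad\langle s\rangle=\sqrt{9+s^2}.$$
Take $c_*>0$ so small that $|\chi|\le\log2$ and $\chi'^2+\chi''<\frac14$. Let
$$\Psi(x_2,x_3)=\sqrt{x_2x_3}\;e^{\chi(\log(x_2/x_3))}.$$
This function is $1$-homogeneous, and $x_2^2\Psi_{22}=(\chi'^2+\chi''-\frac14)\Psi<0$. So it is concave. Consider the uniform probability measures on the convex domains
$$\Lambda=\{0<x_2,x_3<\tfrac15,\ |x_1|<\Psi(x_2,x_3)\},\qquad\Lambda^*=\{0<y_2,y_3<\tfrac15,\ |y_1|<\sqrt{y_2y_3}\}.$$
Proposition 4 applies, including (5).

Since $\Psi\le2\sqrt{x_2x_3}$, we have $x\cdot y\ge0$ on $\overline\Lambda\times\overline{\Lambda^*}$. The strict monotonicity (7), applied to the points $(0,T0)$ and $(T^{-1}0,0)$, forces $T0=0$. We use $(0,0)$ as the base point.

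By uniqueness, $T$ commutes with reflection in the first coordinate. So $u,v$ are even in that coordinate, and monotonicity gives $x_1y_1\ge0$ on $\Gamma$.

**An upper bound for a flux.** Let $M=\operatorname{diag}(0,-1,1)$, and take $h$ so small that $R(h)<\frac15$. Apply the divergence theorem to $\phi(u/h)Mx$ on $\Lambda$ and to $\phi(v/h)My$ on $\Lambda^*$. The second flux is zero, because $My$ is tangent to the cone. Since $x_2\Psi_2-x_3\Psi_3=2\chi'\Psi$, we obtain
$$\mathcal F:=\frac4{|\Lambda|}\iint\phi\Big(\frac{u(\Psi,x_2,x_3)}h\Big)\chi'\Big(\log\frac{x_2}{x_3}\Big)\Psi\,dx_2\,dx_3=\int(\phi'(a)-\phi'(b))\frac{y\cdot Mx}h\,d\pi.$$
On $\Gamma$ we have $|y\cdot Mx|\le x\cdot y=h(a+b)$. Where $\phi'(a)\ne\phi'(b)$, we have $\min(a,b)<1$ and hence $a+b\le2+|a-b|$. Also $|\phi'(a)-\phi'(b)|^2\le2m$. Therefore
$$\mathcal F\le\mathcal D+C\sqrt{\mathcal DV}.\tag{13}$$

**A lower bound if the theorem fails.** Let $\psi(t)=\sqrt t/\log^2t$, which is increasing for large $t$. Suppose that $|Tx|\le|x|e^{\psi(\log(1/|x|))}$ for all small $x\in\overline\Lambda\setminus\{0\}$.

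Let $h=e^{-t}$ with $t$ large. For $i=2,3$ put $k_i=\max_{S_h}x_i$ and $l_i=\max_{S_h^*}y_i$. By symmetry and convexity, these maxima are attained at points with first coordinate $0$. Since $x\cdot y\le u(x)+v(y)$, we get $k_il_i\le2h$.

On the other hand, $|S_h|\le4(k_2k_3)^{3/2}$ and $|S_h^*|\le2(l_2l_3)^{3/2}$. Both volumes are at least $ch^{3/2}$, by (5) and Lemma 1. Hence $l_2l_3\approx h$.

For $r=h^{1/2}e^{-\psi(t)}$, our assumption gives $u(re_i)\le re_i\cdot T(re_i)\le h$. Thus $k_i\ge r$, and
$$ch^{1/2}e^{-\psi(t)}\le l_i\le2h^{1/2}e^{\psi(t)}\qquad(i=2,3).$$

Consider the boundary points $x=(\Psi,x_2,x_3)$ over the rectangle $h/(16l_i)\le x_i\le h/(8l_i)$, $i=2,3$. They satisfy $x\cdot y\le h/2$ for all $y\in S_h^*$. If $y\in\overline{\Lambda^*}$ and $v(y)>h$, then $hy/v(y)\in S_h^*$, so $x\cdot y\le v(y)/2$. It follows that $u(x)\le h/2$.

The rectangle has area comparable to $h$. On it, $\Psi\approx h^{1/2}$ and $|\log(x_2/x_3)|\le3\psi(t)$. Since the integrand defining $\mathcal F$ is nonnegative,
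$$\mathcal F\ge ch^{3/2}\chi'(3\psi(t))\ge cV/\sqrt t.$$
By (13), $\mathcal D/V\ge c/t$ for all large $t$. This contradicts the finiteness of $\int_0^\infty\mathcal D/V\,dt$ in (5). ∎
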